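\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\title{K-stability of log del Pezzo pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{The ground field is $\mathbb{C}$.}

\begin{document}

\begin{abstract}
We show that the K-stability of any log del Pezzo pair is decided by finitely many explicit curves on one log resolution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{section:intro}

Let $X$ be a normal projective surface, and let $\Delta$ be an effective $\mathbb{Q}$-divisor on $X$ such that $(X,\Delta)$ is klt and $L=-(K_X+\Delta)$ is ample.
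For a prime divisor $E$ over $X$, write $A(E)$ for its log discrepancy with respect to $(X,\Delta)$, and set
$$
S(E)=\frac{1}{L^2}\int\limits_0^\infty\vol(L-tE)\,dt,\qquad \beta(E)=A(E)-S(E),\qquad \delta(X,\Delta)=\inf_E\frac{A(E)}{S(E)}.
$$
By \cite{Fujita2019,Li,BlumJonsson,LiuXuZhuang}, the pair is K-semistable exactly when $\delta(X,\Delta)\geqslant 1$, and K-stable exactly when $\delta(X,\Delta)>1$.
It has a K\"ahler--Einstein metric exactly when it is K-polystable \cite{LiuXuZhuang}.

The Calabi problem asks which pairs have such a metric.
For $\Delta=0$, it is solved for smooth surfaces \cite{Tian} and for smoothable ones \cite{OdakaSpottiSun}.
Other results treat one class at a time: Du Val surfaces \cite{Denisova}, weighted hypersurfaces of small index \cite{JohnsonKollar,CheltsovParkShramov,KimWon}, surfaces with a torus action \cite{IltenSuss,Liu}, line arrangements \cite{Fujita2021}, plane curves of low degree \cite{AscherDeVlemingLiu}, and smooth anticanonical boundaries \cite{Szekelyhidi,JeongPark}.
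The difficulty in general is that the infimum runs over all sequences of blow ups at all points of $X$.
For smooth surfaces without boundary, Fujita observed that no blow up is needed to test K-semistability \cite[Proposition~9.8]{Fujita2016}.
We prove a statement of this kind for every pair, with no restriction on the singularities, the Picard rank or the boundary.

Let $\pi\colon\widetilde{X}\to X$ be the minimal resolution.
The surface $\widetilde{X}$ is of Fano type, so it has finitely many negative curves and finitely many conic bundle structures.
Define reduced curves $R\subset B_0\subset B$ in $\widetilde{X}$ as follows:
\begin{itemize}
\item $R$ consists of the $\pi$-exceptional curves and the strict transform of $\mathrm{Supp}(\Delta)$;
\item $B_0$ consists of $R$ and all negative curves;
\item $B$ consists of $B_0$ and all smooth rational curves $C$ with $C^2=0$ such that $B_0\cup C$ fails to have simple normal crossings at some point of $C$.
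\end{itemize}
By generic smoothness, each conic bundle contributes finitely many curves to $B$.
Take the minimal log resolution of $(\widetilde{X},B)$, blow up all nodes of the preimage of $B$, and then blow up all nodes once more.
Call the resulting surface $\widehat{X}$.
Let $\mathcal{E}$ be the set of irreducible components of the preimage of $B$ in $\widehat{X}$.
If $\widetilde{X}$ is $\mathbb{P}^2$ or a Hirzebruch surface, we also put in $\mathcal{E}$ a general line or a general fiber of each ruling, respectively.
The set $\mathcal{E}$ is finite.

\begin{theorem}
\label{theorem:main}
Suppose that $\delta(X,\Delta)\leqslant 1$. Then
$$
\delta(X,\Delta)=\min_{E\in\mathcal{E}}\frac{A(E)}{S(E)},
$$
except possibly when $\delta(X,\Delta)=1$ and $\Delta=cQ$ with $c>0$, where either $X=\mathbb{P}^2$ and $Q$ is a smooth conic, or $X=\mathbb{P}^1\times\mathbb{P}^1$ and $Q$ is a smooth curve of bidegree $(1,1)$.
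\end{theorem}

The two exceptional families carry an action of $\mathrm{PGL}_2(\mathbb{C})$, so none of their members is K-stable.

\begin{corollary}
\label{corollary:main}
The pair $(X,\Delta)$ is K-semistable if and only if $\beta(E)\geqslant 0$ for all $E\in\mathcal{E}$.
It is K-stable if and only if $\beta(E)>0$ for all $E\in\mathcal{E}$ and it lies in neither exceptional family.
\end{corollary}

If $\mathrm{Aut}(X,\Delta)$ contains no $\mathbb{G}_m$, then K-polystability is the same as K-stability, and Corollary~\ref{corollary:main} decides whether a K\"ahler--Einstein metric exists.
If it does contain $\mathbb{G}_m$, the pair has a torus action of complexity at most one, and the criteria of \cite{IltenSuss,Liu} already apply.

The list of divisors becomes much shorter when there is no boundary.

\begin{corollary}
\label{corollary:no-boundary}
Let $X$ be a singular del Pezzo surface with quotient singularities.
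Then $X$ is K-semistable (respectively, K-stable) if and only if $\beta$ is non-negative (respectively, positive) on
\begin{itemize}
\item the negative curves in $\widetilde{X}$, and
\item the exceptional curves of the blow ups of the points where two $\pi$-exceptional curves meet.
\end{itemize}
\end{corollary}

The divisors of the second kind cannot be omitted, see Remark~\ref{remark:example}.
We also obtain an extension of Fujita's criterion for line arrangements \cite{Fujita2021} to transversal curves of any degrees.

\begin{corollary}
\label{corollary:plane}
Let $\sum C_i$ be a simple normal crossing curve in $\mathbb{P}^2$, and let $d_i=\deg(C_i)$.
Let $c_i\in(0,1)$ be rational numbers such that $d=\sum c_id_i<3$.
Then $(\mathbb{P}^2,\sum c_iC_i)$ is K-semistable if and only if $3d_i(1-c_i)\geqslant 3-d$ for all $i$, and $3(c_i+c_j)\leqslant 2d$ for all $i\ne j$.
\end{corollary}

Our proof studies a divisor that computes $\delta(X,\Delta)$, whose existence and basic properties come from \cite{LiuXuZhuang,BlumLiuZhou}.
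We bound its $S$-invariant by the concavity of the restricted volume, as in \cite{Fujita2019b}, and by Zariski decompositions along a flag, as in the Abban--Zhuang method \cite{AbbanZhuang}.
Appendix~\ref{section:monomial} shows when such a divisor can be moved. It adapts the link between finite generation and linearity of $S$ found in \cite{LiuXuZhuang}.

\section{The proof}
\label{section:proof}

We keep the notation of Section~\ref{section:intro}, write $\delta=\delta(X,\Delta)$, and assume that $\delta\leqslant 1$.
The functions $A$ and $S$ extend to real valuations, and $A(v)\geqslant\delta S(v)$ for all of them \cite{BlumJonsson}.
A non-trivial valuation or a prime divisor for which equality holds will be called a \emph{minimizer}.
We use the following facts.
\begin{enumerate}[(a)]
\item Some prime divisor over $X$ is a minimizer. For every minimizer $v$, the associated graded ring of the section ring of $L$ is finitely generated \cite[Theorems~1.1 and 1.2]{LiuXuZhuang}.
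\item A prime divisor $E$ that is a minimizer induces a special test configuration \cite{BlumLiuZhou}.
By Zhuang's criterion \cite[Theorem~4.12]{Xu}, there are $\epsilon\in(0,1)$ and an effective $D\sim_{\mathbb{Q}}(1-\epsilon)L$ such that $(X,\Delta+D)$ is log canonical and $E$ is its only log canonical place.
\end{enumerate}

Let $E$ be a divisorial minimizer whose center on $\widetilde{X}$ is a point $x$.
Let $f\colon Y\to X$ be the birational morphism that extracts only $E$, and let $\Delta_Y$ and $D_Y$ be the strict transforms of $\Delta$ and $D$.
By (b), the pair $(Y,E+\Delta_Y+D_Y)$ is plt and
\begin{equation}
\label{equation:plt}
K_Y+E+\Delta_Y+D_Y\sim_{\mathbb{Q}}-\epsilon f^*L.
\end{equation}
Decreasing $D$ slightly, we see that $Y$ is of Fano type. Hence it is a Mori dream space \cite{BCHM}.

\begin{lemma}
\label{lemma:monomial}
The valuation $\ord_E$ is monomial in suitable local coordinates $(u_1,u_2)$ at $x$, such that every $\pi$-exceptional curve through $x$ is a coordinate axis.
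\end{lemma}

\begin{proof}
Blow up the centers of $E$, starting from $\widetilde{X}$, until $E$ appears on a surface $\widetilde{Y}$.
There $E$ is a $(-1)$-curve, and all other curves that are exceptional over $X$ have self-intersection at most $-2$.
Thus $\widetilde{Y}$ is the minimal resolution of $Y$.
At each step the exceptional curves have simple normal crossings, so $E$ meets at most two of them.
Since $(Y,E)$ is plt, each singular point of $Y$ on $E$ is resolved by a chain that meets $E$ at one end \cite[Theorem~4.15]{KollarMori}.

So the exceptional curves over $\pi(x)$ form a chain on $\widetilde{Y}$, and therefore at every earlier step.
Once a node of this chain is blown up, the new curve is not an end of the chain, and all later centers must be nodes too.
If $x$ is a node, take the two curves through it as axes.
Otherwise, let $\{u_1=0\}$ be the $\pi$-exceptional curve through $x$, if there is one, and let $\{u_2=0\}$ be a transversal smooth germ through the centers that are not nodes.
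In these coordinates all the blow ups are toric.
\end{proof}

Let $(\alpha_1,\alpha_2)$ be the coprime weights of $\ord_E$.
Let $p_i\in E\cong\mathbb{P}^1$ be the point cut out by the strict transform of $\{u_i=0\}$ on the weighted blow up of $\widetilde{X}$.
We call $p_1$ and $p_2$ the \emph{toric} points of $E$.
The surface $Y$ is smooth at the other points of $E$.
It is singular at $p_1$ if and only if $\alpha_2\geqslant 2$ or $\{u_1=0\}$ is $\pi$-exceptional, and symmetrically for $p_2$.

We say that a point $p\in E$ is \emph{marked} if it has one of the following types:
\begin{enumerate}[(I)]
\item $p$ is a singular point of $Y$;
\item $p$ is a smooth point of $Y$ that lies in $\mathrm{Supp}(\Delta_Y)$;
\item $p$ is not of type I or II, and it lies on an irreducible curve $C\ne E$ with $C^2<0$.
\end{enumerate}

Set $a=A(E)$ and $\kappa=-E^2$, where the intersection is taken on $Y$.
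Let $a_0\geqslant a$ be the log discrepancy of $E$ with respect to $(X,0)$.
A point of type I is a cyclic quotient singularity $\frac{1}{l}(1,m)$ with $0<m<l$.
Since $E$ is a $(-1)$-curve on $\widetilde{Y}$, we can choose $m$ so that
\begin{equation}
\label{equation:kappa}
\kappa=1-\sum_{\mathrm{I}}\frac{m}{l},\qquad \kappa a_0=-(K_Y+E)\cdot E=2-\sum_{\mathrm{I}}\Big(1-\frac{1}{l}\Big).
\end{equation}

Let $\tau$ be the pseudo-effective threshold of $E$ with respect to $L$. Then $a\leqslant S(E)<\tau$.
For $t\in[0,\tau]$, let $f^*L-tE=P(t)+N(t)$ be the Zariski decomposition.
The curve $E$ is not a component of $N(t)$, see \cite[\S~6.2]{LazarsfeldMustata}.
The coefficients of $N(t)$ are convex and non-decreasing, and they vanish at $t=0$.
Since $Y$ is a Mori dream space, they are piecewise linear with rational break points, and $\tau$ is rational.
Set
$$
\rho(t)=P(t)\cdot E=\kappa t-N(t)\cdot E.
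$$
This function is concave, and it is positive on $(0,\tau)$. We write $\rho'$ for its right derivative.
The derivative of $P(t)^2$ is $-2\rho(t)$, so that
$$
L^2=2\int\limits_0^\tau\rho(t)\,dt,\qquad S(E)=\frac{2}{L^2}\int\limits_0^\tau t\rho(t)\,dt.
$$

\begin{lemma}
\label{lemma:concave}
One has $\rho(a)+a\rho'(a)\geqslant 0$. If equality holds, then $\delta=1$ and $L^2=2a\rho(a)$.
\end{lemma}

\begin{proof}
Suppose that $\rho(a)+a\rho'(a)\leqslant 0$. Then $\tau\leqslant 2a$ by concavity.
Extend $\rho$ by zero beyond $\tau$. For $0\leqslant u\leqslant a$, concavity gives
$$
\rho(a+u)\leqslant\Big(1-\frac{u}{a}\Big)\rho(a)\leqslant\rho(a-u).
$$
On the other hand,
$$
0\geqslant\beta(E)=\frac{2}{L^2}\int\limits_0^a u\big(\rho(a-u)-\rho(a+u)\big)du.
$$
So all these inequalities are equalities. This gives $\rho(a)+a\rho'(a)=0$, $\delta=1$ and $L^2=2a\rho(a)$.
\end{proof}

Points of type III force $\rho$ to bend no later than at $t=a$.

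\begin{lemma}
\label{lemma:curve}
Let $p$ be a point of type \textup{III}, let $C\ne E$ be a negative curve through $p$, and set $t_C=f^*L\cdot C$.
Then $C$ is smooth and rational, $C\cap E=\{p\}$ and $C\cdot E=1$.
There are positive integers $l$ and $m$ such that
$$
C^2=-\frac{l}{m},\qquad t_C=a-\frac{l-1}{m}-\Delta_Y\cdot C\leqslant a-\frac{l-1}{m}.
$$
For $t_C\leqslant t<\tau$, the coefficient of $C$ in $N(t)$ is at least $\frac{m}{l}(t-t_C)$, and its right derivative is at least $\frac{m}{l}$.
\end{lemma}

\begin{proof}
The coefficient $\gamma$ of $C$ in $\Delta_Y+D_Y$ is less than $1$. So \eqref{equation:plt} gives
$$
(K_Y+E+C)\cdot C\leqslant(1-\gamma)C^2<0.
$$
Since $Y$ is smooth at $p$, we have $E\cdot C\geqslant 1$, and thus $(K_Y+C)\cdot C<-1$.
By adjunction, the normalization of $C$ is rational and the different has degree less than $1$.
A point where $(Y,C)$ is not plt contributes at least $1$ to this degree, and a plt point of index $m$ contributes $1-\frac{1}{m}$, see \cite[\S~3.3]{Kollar}.
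Hence $C$ is smooth and contains at most one singular point of $Y$.
Let $m$ be its index, with $m=1$ if there is no such point.

Then $mC$ is Cartier and $(K_Y+C)\cdot C=-1-\frac{1}{m}$.
So $1\leqslant E\cdot C<1+\frac{1}{m}$, which forces $E\cdot C=1$ and $C\cap E=\{p\}$.
Also $l=-mC^2$ is a positive integer.
The formula for $t_C$ follows from $f^*L=aE-(K_Y+E+\Delta_Y)$.
Here $\Delta_Y\cdot C\geqslant 0$, because $p\notin\mathrm{Supp}(\Delta_Y)$.

Write $N(t)=n(t)C+N_1(t)$, where $C$ is not a component of $N_1(t)$.
If $t>t_C$, then $(f^*L-tE)\cdot C<0$, so that $n(t)>0$ and $P(t)\cdot C=0$. This reads
$$
\frac{l}{m}\,n(t)=t-t_C+N_1(t)\cdot C.
$$
The last term is non-negative and non-decreasing, which gives the remaining assertions.
\end{proof}

In particular, distinct points of type III lie on distinct curves.
Choose any collection of such points, with one curve through each. Summing over this collection, we get
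\begin{equation}
\label{equation:rho}
\rho(a)\leqslant\kappa a-\sum_{\mathrm{III}}\Big(1-\frac{1}{l}\Big),\qquad \rho'(a)\leqslant\kappa-\sum_{\mathrm{III}}\frac{m}{l}.
\end{equation}
Thus points of type III enter \eqref{equation:rho} in the same way as points of type I enter \eqref{equation:kappa}. This leads to the main estimate.

\begin{proposition}
\label{proposition:two-points}
Suppose that $E$ is not the exceptional curve of the blow up of a singular point of $R$.
Then $E$ has at most two marked points of types \textup{I} and \textup{III} in total.
\end{proposition}

\begin{proof}
Suppose not. Choose three such points, including all points of type I, and let $(l_i,m_i)$ be the corresponding integers. Set
$$
h=\frac{1}{l_1}+\frac{1}{l_2}+\frac{1}{l_3}-1,\qquad \mu=1-\frac{m_1}{l_1}-\frac{m_2}{l_2}-\frac{m_3}{l_3}.
$$
Then $\mu\leqslant -h$. Let $\sigma$ be the sum of $1-\frac{1}{l_i}$ over the chosen points of type III.
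By \eqref{equation:kappa} and \eqref{equation:rho},
$$
h=\kappa a_0-\sigma\geqslant\rho(a)>0,\qquad \rho(a)+a\rho'(a)\leqslant g(a),
$$
where $g(z)=(\kappa+\mu)z-\sigma$.
Since $g(0)\leqslant 0$ and $0<a\leqslant a_0$, we will contradict Lemma~\ref{lemma:concave} once we show that $g(a_0)<0$.
Note that $g(a_0)=h+a_0\mu\leqslant(1-a_0)h$. So we are done if $a_0>1$.

If there is at most one point of type I, then $\kappa a_0>1\geqslant\kappa$ by \eqref{equation:kappa}, and $a_0>1$.

Suppose that there are two. We claim that $\kappa<\frac{1}{2}$.
Indeed, we have $\kappa\leqslant\frac{1}{\alpha_1\alpha_2}$, and this inequality is strict when $x$ lies on a $\pi$-exceptional curve.
If $\alpha_1\alpha_2=1$, then both axes are $\pi$-exceptional, which is excluded by assumption.
If $\alpha_1\alpha_2=2$, then at least one axis is $\pi$-exceptional. The claim follows.

Let the third point be the one of type III.
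If $l_3\geqslant 2$, then $\kappa a_0>\sigma\geqslant\frac{1}{2}$, so that $a_0>1$.
If $l_3=1$, then $g(a_0)=(2\kappa-m_3)a_0<0$.
\end{proof}

A minimizer with few marked points can be moved. The following result is proved in Appendix~\ref{section:monomial}.

\begin{proposition}
\label{proposition:move}
There is a divisorial minimizer $E$ of one of the following kinds:
\begin{enumerate}[\rm(i)]
\item $E$ is a curve in $\widetilde{X}$;
\item $E$ is the exceptional curve of the blow up of a singular point of $R$;
\item $E$ is exceptional over $\widetilde{X}$ and has at least three marked points.
\end{enumerate}
\end{proposition}

Divisors of kind (ii) belong to $\mathcal{E}$. Those of kind (i) are handled by the next lemma.

\begin{lemma}
\label{lemma:nef}
Let $C\subset\widetilde{X}$ be a minimizer that is not a component of $B$.
If $\widetilde{X}$ has Picard rank at least $3$, then some negative curve in $\widetilde{X}$ is a minimizer.
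Otherwise, a general line or a general fiber of a ruling is a minimizer.
\end{lemma}

\begin{proof}
We have $A(C)=1$ and $C^2\geqslant 0$. By (b) and adjunction, $C$ is smooth and rational.
Suppose that $F$ is an irreducible curve in $\widetilde{X}$ with $|C-F|\ne\varnothing$.
Then $S(F)\geqslant S(C)$ and $A(F)\leqslant 1$, so that $F$ is a minimizer.
If the Picard rank is at most $2$, we can take for $F$ a general line or a general fiber of a suitable ruling.
In general, the system $|C|$ is free and maps $\widetilde{X}$ onto $\mathbb{P}^1$, or birationally onto a surface of minimal degree.
If the Picard rank is at least $3$, this map contracts a negative curve, which we take for $F$.
\end{proof}

For divisors of kind (iii), we need one more observation.

\begin{lemma}
\label{lemma:snc}
Let $B'\subset\widetilde{X}$ be a curve that contains $x$ and all $\pi$-exceptional curves.
Let $Z\to\widetilde{X}$ be a composition of blow ups such that the preimage of $B'$ has simple normal crossings over $x$.
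If $E$ is exceptional over $Z$, then at most two points of $E$ are singular on $Y$ or lie on the strict transform of $B'$.
\end{lemma}

\begin{proof}
Blow up the centers of $E$, starting from $Z$, until $E$ appears.
On this surface, $E$ meets the rest of the preimage of $B'$ in at most two points.
The surface dominates $\widetilde{Y}$, so every point in the statement is one of these.
\end{proof}

We can now prove Theorem~\ref{theorem:main}.
Let $E$ be a minimizer of kind (iii).
The set $\mathcal{E}$ contains the exceptional curves of the minimal log resolution of $(\widetilde{X},B)$, and those of the blow ups of the singular points of $B$.
So we may assume that $E$ is none of them.

By Proposition~\ref{proposition:two-points}, the curve $E$ has at most two points of types I and III.
Hence it has a point of type II. In particular, $x\in R$ and $a<a_0$.
By Lemma~\ref{lemma:snc}, at most two points of $E$ are of type I or lie on the strict transform of $B$.
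So there is at most one point of type I, and we have two cases.

\medskip
\noindent\emph{Case 1: there is no point of type \textup{I}.}
Then $f$ is the blow up of a smooth point, so $\kappa=1$ and $B$ is smooth at $x$.
Thus there is exactly one point of type II, and there are two points of type III.
Let $C_1$ and $C_2$ be negative curves through the latter.
They do not come from components of $B$, so their strict transforms on $\widetilde{X}$ have non-negative self-intersection.
Hence $C_i^2\geqslant -1$, with equality only if $f(C_i)$ lies in the smooth locus of $X$ and $f(C_i)^2=0$.

Now \eqref{equation:rho} gives $\rho(a)\leqslant a$ and $\rho'(a)\leqslant -1$.
By Lemma~\ref{lemma:concave}, both are equalities, $\delta=1$ and $L^2=2a^2$.
By Lemma~\ref{lemma:curve}, it follows that $C_i^2=-1$, $t_{C_i}=a$ and $\Delta_Y\cdot C_i=0$.

Set $M=f(C_1)+f(C_2)$. Then $M^2\geqslant 2$ and $(L\cdot M)^2=4a^2\leqslant L^2M^2$.
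By the Hodge index theorem, $M^2=2$ and $L\equiv aM$.
So the two pencils $|f(C_i)|$ define a finite birational morphism $X\to\mathbb{P}^1\times\mathbb{P}^1$, which is an isomorphism.
Every component $Q$ of $\Delta$ satisfies $Q\cdot f(C_i)=\mathrm{mult}_x(Q)$ for $i=1,2$.
Since $B$ is smooth at $x$, there is only one component, and it has bidegree $(1,1)$.
This is the second exception in Theorem~\ref{theorem:main}.

\medskip
\noindent\emph{Case 2: there is one point of type \textup{I}.}
Then $E$ has exactly one marked point of each type.
Let $C$ be a negative curve through the point of type III, and let $\widetilde{C}$ be its strict transform on $\widetilde{X}$.
Then $\widetilde{C}\not\subset B$, so that $\widetilde{C}^2\geqslant 0$.
One of the weights $\alpha_i$ equals $1$, so $\widetilde{C}$ is a smooth rational curve by Lemma~\ref{lemma:curve}.
If $\widetilde{C}^2=0$, then $B_0\cup\widetilde{C}$ has simple normal crossings at $x$ by the definition of $B$.
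This contradicts Lemma~\ref{lemma:snc} with $Z=\widetilde{X}$. Therefore
$$
c=f(C)^2\geqslant\widetilde{C}^2\geqslant 1.
$$

Set $w=\frac{1}{\kappa}$ and $\lambda=-C^2=\frac{l}{m}$. Since $C\cdot E=1$, we have $c=w-\lambda$.
Let $l_0$ be the index of the point of type I.
By \eqref{equation:kappa}, we have $\kappa\geqslant\frac{1}{l_0}$ and $a_0=w+\eta$, where $\eta=\frac{w}{l_0}\leqslant 1$.
Consider the function
$$
\rho_1(t)=\frac{t}{w}-\frac{\max\{t-t_C,0\}}{\lambda}.
$$
Its graph is a triangle with vertices over $0$, $t_C$ and $\frac{w}{c}t_C$.
By Lemma~\ref{lemma:curve}, we have $\rho\leqslant\rho_1$ on $[0,\tau]$, and $\rho'\leqslant\rho_1'<0$ on $[t_C,\tau)$.

The ratio $\rho/\rho_1$ is non-increasing.
On $(0,t_C]$ this follows from concavity, and on $[t_C,\tau)$ it follows from $\rho'\rho_1-\rho\rho_1'\leqslant\rho_1'(\rho_1-\rho)\leqslant 0$.
So the mean of $t$ with respect to $\rho$ is at most its mean with respect to $\rho_1$:
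\begin{equation}
\label{equation:triangle}
3a\leqslant 3S(E)\leqslant t_C\Big(1+\frac{w}{c}\Big).
\end{equation}
The second inequality is strict unless $\rho=\rho_1$ on the whole base of the triangle.

Since $t_C\leqslant a$, we get $w\geqslant 2c$. Hence the linear function
$$
q(z)=\Big(z-\lambda+\frac{1}{m}\Big)\Big(1+\frac{w}{c}\Big)-3z
$$
is non-decreasing. Moreover, $q(a)\geqslant 0$ by \eqref{equation:triangle} and Lemma~\ref{lemma:curve}. On the other hand,
$$
q(a_0)\leqslant(c+\eta+1)\Big(1+\frac{w}{c}\Big)-3(w+\eta)=c+1-2\eta-w\Big(2-\frac{1+\eta}{c}\Big)\leqslant 3-3c\leqslant 0,
$$
where we used $1+\eta\leqslant 2c$ and $w\geqslant 2c$.
As $a<a_0$, the function $q$ vanishes identically. Thus $c=1$ and $w=2$, and both inequalities in \eqref{equation:triangle} are equalities.
This gives $\delta=1$, $t_C=a$, $\Delta_Y\cdot C=0$ and $L^2=a^2$.

Since $c=\widetilde{C}^2=1$, the curve $f(C)$ lies in the smooth locus of $X$.
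The Hodge index theorem gives $L\equiv af(C)$.
So $X=\mathbb{P}^2$, the curve $f(C)$ is a line, and $E$ has weights $(1,2)$.
Thus $E$ is obtained by blowing up $x$ and then a point where the new curve meets the strict transform of $\Delta$.

If $B$ is singular at $x$, then $\widehat{X}$ dominates both of these blow ups, and $E\in\mathcal{E}$.
Suppose that $B$ is smooth at $x$.
Since $\Delta_Y\cdot C=0$, every component $Q$ of $\Delta$ satisfies $\deg(Q)=\ord_E(Q)$.
So there is only one component. It is smooth at $x$ and tangent to $f(C)$, which gives $\deg(Q)=2$.
This is the first exception, and the proof of Theorem~\ref{theorem:main} is complete.

\medskip

Corollary~\ref{corollary:main} follows at once.
For Corollary~\ref{corollary:no-boundary}, note that there are no points of type II when $\Delta=0$.
So, if $\delta\leqslant 1$, Propositions~\ref{proposition:two-points} and \ref{proposition:move} give a minimizer of kind (i) or (ii), and we apply Lemma~\ref{lemma:nef}.
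If $\widetilde{X}$ has Picard rank $2$, then $X=\mathbb{P}(1,1,n)$, and a fiber and the negative section both have $\frac{A}{S}=\frac{3}{n+2}$.

For Corollary~\ref{corollary:plane}, note that Cases 1 and 2 do not occur when $\delta<1$, and that $B=\sum C_i$ already has simple normal crossings.
So it is enough to test a general line, the curves $C_i$, and the blow ups of the nodes.
Their $\beta$-invariants are $\frac{d}{3}$, $1-c_i-\frac{3-d}{3d_i}$ and $\frac{2d}{3}-c_i-c_j$, respectively.

\begin{remark}
\label{remark:example}
Let $y,z,t,x$ be coordinates of weights $1,1,2,3$.
Let $X$ be the quotient of the surface $\{xt=y^5+z^5\}\subset\mathbb{P}(1,1,2,3)$ by the action $(y,z)\mapsto(\zeta y,\zeta^{-1}z)$, where $\zeta^5=1$.
Then $X$ has one singular point of type $\frac{1}{15}(1,4)$ and one of type $\mathbb{A}_9$.
Every curve in $X$ comes from a form of some degree $k\geqslant 1$, and it has $\beta=1-\frac{2}{3k}>0$.

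Consider the monomial valuations at the two singular points that give $y$ and $z$ the weights $w_1\leqslant w_2$, in either order.
Their graded rings are again hypersurface rings, and the Hilbert series give
$$
\beta=\frac{w_2-2w_1}{3}\ \text{ at the first point},\qquad \beta=\frac{3w_2-w_1}{9}\ \text{ at the second point}.
$$
The two $\pi$-exceptional curves over the first point have weights $\frac{1}{15}(1,4)$ and $\frac{1}{15}(4,1)$.
So $\beta>0$ for every curve in $\widetilde{X}$.
But the blow up of the intersection of these two curves has weights $\frac{1}{3}(1,1)$ and $\beta=-\frac{1}{9}$. Hence $X$ is K-unstable.
\end{remark}

\appendix

\section{Monomial minimizers}
\label{section:monomial}

Here we prove Proposition~\ref{proposition:move}.
Let $x\in\widetilde{X}$ be a point, and let $(u_1,u_2)$ be local coordinates at $x$ such that every $\pi$-exceptional curve through $x$ is an axis.
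For $\mathbf{w}\in\mathbb{R}_{>0}^2$, let $v_{\mathbf{w}}$ be the monomial valuation with weights $\mathbf{w}$.
Write $K_{\widetilde{X}}+\widetilde{\Delta}=\pi^*(K_X+\Delta)$. Then
$$
A(v_{\mathbf{w}})=w_1+w_2-v_{\mathbf{w}}(\widetilde{\Delta}).
$$
The function $S(v_{\mathbf{w}})$ is homogeneous and non-decreasing in each weight, so it is continuous.
Hence the weights of minimizers form a closed subset of $\mathbb{R}_{>0}^2$.

\begin{lemma}
\label{lemma:limit}
Suppose that $\{u_2=0\}$ is the germ of an irreducible curve $C\subset\widetilde{X}$.
If $v_{(1,b)}$ is a minimizer for arbitrarily large $b$, then $C$ is a minimizer.
\end{lemma}

\begin{proof}
The Okounkov body of $\pi^*L$ for the flag $x\in C$ is bounded.
So there is a constant $k$ such that $v_{(\varepsilon,1)}(s)\leqslant\ord_C(s)+\varepsilon kM$ for every non-zero section $s$ of every Cartier multiple $ML$.
Thus $S(v_{(\varepsilon,1)})\leqslant S(C)+\varepsilon k$.
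Since $A(v_{(\varepsilon,1)})\to A(C)$ as $\varepsilon\to 0$, we get $A(C)\leqslant\delta S(C)$.
\end{proof}

\begin{lemma}
\label{lemma:open}
Let $v=v_{\mathbf{w}_0}$ be a minimizer.
Suppose that either its weights are linearly independent over $\mathbb{Q}$, or $v$ is proportional to $\ord_E$ and all marked points of $E$ are toric.
Then $v_{\mathbf{w}}$ is a minimizer for all $\mathbf{w}$ close to $\mathbf{w}_0$.
\end{lemma}

\begin{proof}
For a non-zero section $s$ of $ML$, expand $s$ at $x$ and take its $v$-initial form.
Let $\nu(s)\in\mathbb{Z}^2$ be the exponent of the monomial in this form that has the lowest power of $u_1$.
Let $\Sigma$ be the Okounkov body of $L$ for the valuation $\nu$, that is, the closed convex hull of all points $\nu(s)/M$.
We claim that $\Sigma$ is the convex hull of finitely many points $\nu(s_i)/M_i$ such that each $s_i$ has a monomial initial form.

If the weights are independent, then all initial forms are monomials, and the claim follows from the finite generation in (a).

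Suppose that $v$ is proportional to $\ord_E$, and use the notation of Section~\ref{section:proof}.
If $\ord_E(s)=Mt$, then the divisor of $f^*s$ equals $M(tE+N(t)+G)$, where $G\sim_{\mathbb{Q}}P(t)$ is effective and does not contain $E$.
The initial form of $s$ is a monomial if and only if $N(t)+G$ meets $E$ only at toric points.
After a linear change of coordinates, $\nu(s)/M$ becomes $(t,y)$, where $y$ is the local intersection number of $N(t)+G$ and $E$ at $p_1$.
So $\Sigma$ is contained in the rational polygon
$$
\Big\{(t,y)\ \Big\vert\ 0\leqslant t\leqslant\tau,\ \ 0\leqslant y-\big(N(t)\cdot E\big)_{p_1}\leqslant\rho(t)\Big\}.
$$

Now fix a rational $t\in[0,\tau]$ and a sufficiently divisible $M$.
By \eqref{equation:plt}, the divisor
$$
MP(t)-E-(K_Y+\Delta_Y+D_Y)\sim_{\mathbb{Q}}MP(t)+\epsilon f^*L
$$
is nef and big.
By the Kawamata--Viehweg vanishing theorem, every section of $MP(t)\vert_E$ lifts to $Y$.
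Since $E\cong\mathbb{P}^1$, we can choose $G$ with $G\vert_E=\rho(t)p_1$, and also with $G\vert_E=\rho(t)p_2$.
The divisor $N(t)$ consists of negative curves, so it meets $E$ only at marked points, and these are toric.
Hence both ends of the slice over $t$ come from sections with monomial initial forms.
This applies to all vertices of the polygon, and the claim follows.

For $\mathbf{w}$ close to $\mathbf{w}_0$, we have $v_{\mathbf{w}}(s_i)=\langle\mathbf{w},\nu(s_i)\rangle$ for all $i$.
The number $S(v_{\mathbf{w}})$ is the mean over $\Sigma$ of the concave transform of $v_{\mathbf{w}}$, see \cite{BoucksomChen,Boucksom}.
This is a concave function whose value at $\nu(s)/M$ is at least $v_{\mathbf{w}}(s)/M$.
By the claim, it dominates $\langle\mathbf{w},\cdot\rangle$ on $\Sigma$.
So $S(v_{\mathbf{w}})\geqslant\langle\mathbf{w},\mathbf{b}\rangle$, where $\mathbf{b}$ is the barycenter of $\Sigma$.
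Equality holds at $\mathbf{w}_0$, since $v(s)=\langle\mathbf{w}_0,\nu(s)\rangle$ for every $s$.

Each component of $\widetilde{\Delta}$ has a monomial $v$-initial form, so $A(v_{\mathbf{w}})$ is linear near $\mathbf{w}_0$. There we have
$$
0\leqslant A(v_{\mathbf{w}})-\delta S(v_{\mathbf{w}})\leqslant A(v_{\mathbf{w}})-\delta\langle\mathbf{w},\mathbf{b}\rangle.
$$
The right hand side is linear and non-negative near $\mathbf{w}_0$, and it vanishes at $\mathbf{w}_0$. Hence it is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:move}]
Suppose that there is no minimizer of kind (i), (ii) or (iii).
Then every divisorial minimizer is exceptional over $\widetilde{X}$ and has at most two marked points.

By (a) and Lemma~\ref{lemma:monomial}, there are a point $x$ and coordinates as above such that $v_{(1,b)}$ is a minimizer for some $b\geqslant 1$.
Take the smallest such $b$, and suppose that $b>1$.
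By Lemma~\ref{lemma:open}, the number $b$ is rational, so that $v_{(1,b)}$ corresponds to a divisor $E$.
Its point $p_1$ is of type I.
If $p_2$ is also of type I, then all marked points are toric.
If it is not, then $b$ is an integer and $\{u_2=0\}$ is not $\pi$-exceptional.
In this case, replacing $u_2$ by $u_2+\gamma u_1^b$ moves $p_2$ to any prescribed point of $E\setminus\{p_1\}$, and does not change $v_{(1,b')}$ for $b'\leqslant b$.
So we may again assume that all marked points are toric.
Now Lemma~\ref{lemma:open} contradicts the choice of $b$.
Therefore $b=1$, that is, the exceptional curve $E$ of the blow up of $x$ is a minimizer.
By our assumption, $x$ is not a singular point of $R$.

Suppose first that $E$ has no marked points. Then $Y$ is smooth along $E$, and $a=2$.
Take an extremal ray of the Mori cone of $Y$ that is positive on $E$.
It is not spanned by a negative curve, so it defines a fibration $Y\to\mathbb{P}^1$ with irreducible fibers.
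Since $f^*L-aE$ is big, a general fiber $\ell$ satisfies $(K_Y+E)\cdot\ell<0$.
Hence $\ell\cong\mathbb{P}^1$ and $E\cdot\ell=1$.
As $E$ is Cartier, all fibers are reduced, so that $Y=\mathbb{F}_1$ and $X=\mathbb{P}^2$.
Both $E$ and a general line then have $\frac{A}{S}=\frac{3}{\deg(L)}$.
So a general line is a minimizer, which is a contradiction.

Thus $E$ has a marked point.
If $x\in R$, let $C$ be the component of $R$ through $x$.
If $x\notin R$, then the marked point is of type III, and we let $C\subset\widetilde{X}$ be the strict transform of a negative curve through it.
In both cases $C$ is smooth at $x$, in the second case by Lemma~\ref{lemma:curve}.
Choose new coordinates with $C=\{u_2=0\}$.
By Lemma~\ref{lemma:limit}, there is a largest $b\geqslant 1$ such that $v_{(1,b)}$ is a minimizer.
By Lemma~\ref{lemma:open}, this $b$ is rational. Let $E'$ be the corresponding divisor.

The point $p_2\in E'$ is marked.
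This is clear if $C\subset R$.
Otherwise, the strict transform of $C$ passes through $p_2$ and has self-intersection $\pi(C)^2-b\leqslant\pi(C)^2-1<0$.
If $b>1$, then $p_1$ is of type I, so all marked points of $E'$ are toric.
If $b=1$, we arrange the same by replacing $u_1$ with $u_1+\gamma u_2$, which does not change $v_{(1,b')}$ for $b'\geqslant 1$.
In either case, Lemma~\ref{lemma:open} contradicts the choice of $b$.
\end{proof}

\end{document}
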